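\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\boldsymbol{\gamma}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Poisson statistics for long closed geodesics\\ on random hyperbolic surfaces}
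\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the length spectrum of a Weil-Petersson random closed hyperbolic surface of genus $g$ is locally a Poisson process around every length $L$ with $L\to\infty$ and $L/g\to0$. The mean spacing there is about $2Le^{-L}$, whereas the theorem of Mirzakhani and Petri concerns bounded lengths. The same law holds with $o(\sqrt g)$ cusps when $\log g\ll L\ll g$. It follows that, on a single typical surface, the gaps between consecutive lengths are exponentially distributed. The main tool is a deterministic lower bound for linear combinations of gradients of length functions.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the spacing of the lengths of long closed geodesics on a random hyperbolic surface. The model is the Weil-Petersson probability measure $\PP_{g,n}$ on the moduli space $\M_{g,n}$ of surfaces of genus $g$ with $n=n(g)$ cusps. Closed geodesics are primitive and unoriented unless stated otherwise. Put
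\[
\Lambda(t)=\int_0^t\frac{2\sinh^2(x/2)}{x}\df x\sim\frac{e^t}{2t},
\]
and write $\Lambda(J)$ for the mass of a set $J$ under $\mathrm{d}\Lambda$.

Mirzakhani and Petri \cite{MP} proved for $n=0$, and Gatignol and Thomas \cite{GT} for $n^2/g\to0$, that the numbers $\Lambda(\ell_\gamma)$ converge as $g\to\infty$ to a Poisson process of intensity one on $[0,\infty)$. These theorems describe a bounded number of geodesics at the bottom of the length spectrum. The Poisson law is also expected to hold high in the spectrum, where exponentially many lengths lie in each unit interval. This expectation comes from the study of periodic orbits of chaotic systems, see for instance \cite{HS}. We prove it for lengths that are small compared with the area.

\subsection{Main results}

Let $L=L(g)$, and write $a\ll b$ for $a/b\to0$. Our range of parameters is
\begin{equation}\label{eq:range}
n=0\ \text{ and }\ 1\ll L\ll g,\qquad\text{or}\qquad n\ll\sqrt g\ \text{ and }\ \log g\ll L\ll g.
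\end{equation}
For real $a<b$, let $N_{L,[a,b]}(X)$ be the number of closed geodesics $\gamma$ on $X$ with $\Lambda(\ell_\gamma)-\Lambda(L)\in[a,b]$. The corresponding window of lengths has width about $2(b-a)Le^{-L}$.

\begin{theorem}\label{thm:poisson}
Assume \eqref{eq:range} and fix $a_1<b_1<\dots<a_l<b_l$. As $g\to\infty$, the vector
\[
\big(N_{L,[a_1,b_1]},\dots,N_{L,[a_l,b_l]}\big)
\]
converges in distribution to a vector of independent Poisson variables with means $b_i-a_i$.
\end{theorem}

For example, at $L=g^{0.99}$ the theorem resolves the length spectrum on a scale of roughly $\exp(-g^{0.99})$, although the geodesics involved typically cross themselves. Wider windows have Gaussian fluctuations, with the variance of the Poisson process.

\begin{theorem}\label{thm:clt}
Assume \eqref{eq:range}, and let $b=b(g)\to\infty$ with $\log b\ll L$. Then $(N_{L,[0,b]}-b)/\sqrt b$ converges in distribution to a standard Gaussian.
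\end{theorem}

Above the logarithmic scale these laws do not depend on the exact solvability of the Weil-Petersson model. For $0<\kappa\le\frac14$, call $X\in\M_{g,n}$ \emph{$\kappa$-regular} if its Laplacian has no spectrum in $(0,\kappa)$, its systole is at least $g^{-1/\kappa}$, and the points of injectivity radius less than $\kappa\log g$ have total area at most $g^{1-\kappa}$.

\begin{theorem}\label{thm:general}
Fix $\kappa$, and let $n\le g$ and $\log g\ll L\ll g$. Let $\nu_g$ be a probability measure on $\M_{g,n}$ with a positive density whose logarithm is $e^{o(L)}$-Lipschitz for the Weil-Petersson metric. Suppose that a $\nu_g$-random surface is $\kappa$-regular with probability tending to $1$. Then the conclusions of Theorems \ref{thm:poisson} and \ref{thm:clt} hold under $\nu_g$.
\end{theorem}

\subsection{Proof ideas and further discussion}

As in \cite{MP,GT}, we compute factorial moments, that is, expected numbers of tuples of distinct closed geodesics with prescribed lengths. In those papers the relevant tuples are simple and disjoint, so Mirzakhani's integration formula evaluates the expectation. Beyond length $\sqrt g$ most geodesics are not simple \cite{WX}, and we proceed differently.

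The prime geodesic theorem counts tuples whose vector of lengths lies in a box of side $e^{-\eta L}$, for small $\eta>0$. To pass to boxes of side $e^{-L}$, we translate the vector of lengths by flowing along the Weil-Petersson gradients of the length functions. The flow nearly preserves the measure, provided that
\[
\sigma(\gamma_1,\dots,\gamma_k)=\min_{c_1^2+\dots+c_k^2=1}\Big\|\sum_ic_i\nabla\ell_{\gamma_i}\Big\|
\]
is not too small. This is in the spirit of the estimates of Wegner and Minami for random Schr\"odinger operators \cite{Weg,Min}.

The difficulty is that $\sigma$ can be tiny or zero. Distinct curves can have equal lengths on all of Teichm\"uller space \cite{Ra}. Moreover, a close self-encounter of a geodesic produces a partner with almost the same length function \cite{SR}. We show that this degeneracy is controlled as soon as all but one of the curves are typical in the following sense.

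\begin{definition}\label{def:sparse}
Let $\gamma_1,\dots,\gamma_k$ be distinct closed geodesics, parametrized by arc length. A time $t$ on $\gamma_i$ is \emph{$r$-isolated} if the open ball of radius $r$ about the point $\tilde\gamma_i(t)$ of a lift to $\HH$ meets no other lift of any of $\gamma_1,\dots,\gamma_k$. Given $L$, the tuple is \emph{$(r,\eps)$-sparse} if, in one period of each $\gamma_i$, the times that are not $r$-isolated have measure at most $\eps L$.
\end{definition}

\begin{theorem}\label{thm:gradient}
For $k\ge0$ and $0<\eps<\frac1{10}$ there are $r$ and $C$ with the following property. Let $L\ge C$ and $0<s\le1$, and let $X$ be a hyperbolic surface of finite area greater than $5(k+1)(L+3)$ with $\sys(X)\ge s$. Let $(\gamma_1,\dots,\gamma_k)$ be an $(r,\eps)$-sparse tuple with lengths in $[L-3,L+3]$.
\begin{enumerate}[(i)]
\item If $k\ge1$, then $\sigma(\gamma_1,\dots,\gamma_k)\ge s/C$.
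\item For every other closed geodesic $\gamma_0$ of length at most $L+3$,
\[
\sigma(\gamma_0,\gamma_1,\dots,\gamma_k)\ge C^{-1}s^6L^{-3}e^{-7\eps L}.
\]
\end{enumerate}
\end{theorem}

Nothing is assumed about the shape of $\gamma_0$. This lets us prove, one curve at a time, that with high probability every tuple of bounded size in the observed window is sparse.

The method needs the curves to leave most of the surface uncovered, so it stops when $L$ reaches the order of $g$. We prove nothing for longer geodesics, and in particular nothing about a fixed surface as $L\to\infty$. For surfaces with cusps we also leave open the range $1\ll L=O(\log g)$.

\subsection{Corollaries on gaps and perturbations}

The Poisson law can be read off from a single surface. List the numbers $\Lambda(\ell_\gamma)$ with multiplicity as $y_1\le y_2\le\cdots$, and let $I=[\Lambda(L-1),\Lambda(L)]$.

\begin{corollary}\label{cor:gaps}
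Under the hypotheses of Theorem \ref{thm:poisson} or Theorem \ref{thm:general}, for every $x\ge0$,
\[
\frac{\#\{j:\ y_j\in I,\ y_{j+1}-y_j>x\}}{\#\{j:\ y_j\in I\}}\longrightarrow e^{-x}\qquad\text{in probability.}
\]
In particular, the proportion of geodesics with length in $[L-1,L]$ that share their length with another geodesic tends to $0$ in probability.
\end{corollary}

The second corollary concerns small perturbations of a given surface.

\begin{corollary}\label{cor:perturb}
Let $X_g\in\M_{g,0}$ be $\kappa$-regular and let $A$ be large enough in terms of $\kappa$. Let $\nu_g$ have density proportional to $\exp(-g^Ad_{\rm WP}(X,X_g))$. Then $d_{\rm WP}(X,X_g)\le g^{-A/2}$ with probability tending to $1$. For $\log g\ll L\ll g$, the conclusions of Theorems \ref{thm:poisson} and \ref{thm:clt} and of Corollary \ref{cor:gaps} hold under $\nu_g$.
\end{corollary}

Principal congruence covers of a closed arithmetic surface are $\kappa$-regular in large genus, by Selberg's spectral gap and the systole bound of \cite{BSa}. Their length spectra have exponentially large multiplicities, yet a polynomially small perturbation makes them Poissonian.

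\subsection{Comparison to related literature}

Besides \cite{MP,GT}, a Poisson limit for the shortest geodesics was obtained by Hide and Thomas \cite{HT} on spheres with many cusps. For long geodesics on random surfaces, Wu and Xue \cite{WX} proved a prime geodesic theorem and located the transition from simple to non-simple geodesics at length $\sqrt g$. Dozier and Sapir \cite{DS} used the spectral gap to study when typical geodesics self-intersect and fill. Counts in short intervals and their Gaussian fluctuations are the subject of recent papers of Rudnick \cite{Ru} and Leung \cite{Le}. On a fixed surface, Pollicott and Sharp \cite{PS} studied pairs of lengths in windows much wider than the mean spacing, and Dolgopyat and Jakobson \cite{DJ} studied extremely small gaps. We know of no earlier limit law at the scale of the mean spacing for lengths beyond the order $\log g$.

The potential used in Section \ref{sec:grad} comes from the correspondence between weighted geodesics, Codazzi tensors and flat spacetimes \cite{Me,BSe,BF}. Section \ref{sec:long} uses the classical bound for visits of an expander walk to a small set \cite{AKS}. Section \ref{sec:short} follows the counting method of \cite{MP,WX}.

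\section{Definitions and background}

Constants $C,c>0$, and terms $o(L)$, may depend on fixed parameters such as $k,r,\eps,\kappa$. They do not depend on the surface. We write $X=\Gamma\backslash\HH$, and $s\in(0,1]$ always denotes a lower bound for $\sys(X)$, the length of a shortest closed geodesic.

\subsection{Length functions}

Tangent vectors to Teichm\"uller space are harmonic Beltrami differentials $\mu$, with Weil-Petersson norm $\|\mu\|$. To a geodesic line $\lambda\subset\HH$ we attach the quadratic differential $\Theta_\lambda$, which equals $\mathrm{d}z^2/z^2$ when $\lambda$ is the imaginary axis. For a closed geodesic $\gamma$, let $\Theta_\gamma$ be the sum of the $\Theta_\lambda$ over its lifts. Gardiner's formula \cite{Ga} reads $\mathrm{d}\ell_\gamma(\mu)=\frac2\pi\operatorname{Re}\int_X\mu\Theta_\gamma$. Thus $\nabla\ell_\gamma$ is a fixed multiple of the harmonic Beltrami differential associated with $\Theta_\gamma$.

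\begin{lemma}\label{lem:wp}
With absolute constants, the following hold.
\begin{enumerate}[(i)]
\item $\sup_X|\mu|\le Cs^{-1}\|\mu\|$.
\item The norm of $\nabla\ell_\gamma$, and the norm and trace of $\Hess\ell_\gamma$, are at most $Cs^{-2}\ell_\gamma$.
\item A marked surface at distance $d\le cs$ from $X$ is $e^{Cd/s}$-bi-Lipschitz to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the mean value inequality, combined with the maximum principle in the cusps; see \cite{BW}. It implies that $\sum_j|\mu_j(x)|^2\le Cs^{-2}$ for any orthonormal basis $(\mu_j)$. The gradient bound follows from (i) and $\int_X|\Theta_\gamma|\le C\ell_\gamma$. By the second variation formulas of Wolpert \cite{Wp} and Wolf \cite{Wf}, there is a positive measure $m_\gamma$ on $X$, of mass at most $C\ell_\gamma$, such that
\[
0\le\Hess\ell_\gamma(\mu,\mu)\le\int_X|\mu|^2\df m_\gamma\qquad\text{for all }\mu.
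\]
Summing over the basis bounds the trace, and hence the norm. For (iii), a path with velocity $\mu$ lifts to a path of hyperbolic metrics whose logarithmic derivative is at most $C|\mu|$. Apply (i) along the path, on which the systole stays above $s/2$.
\end{proof}

We will also use the crude bound
\begin{equation}\label{eq:crude}
\#\{\gamma:\ \ell_\gamma\le t\}\le C(g+n)s^{-4}e^t .
\end{equation}
To see it, note that every closed geodesic leaves the standard cusp neighbourhoods, outside of which $\inj\ge cs$. That region is covered by $C(g+n)s^{-2}$ balls of radius $cs$. At each centre there are at most $Cs^{-2}e^t$ geodesic loops of length at most $t+2$.

\subsection{Sparse tuples}

Subtuples of a sparse tuple are sparse, and the empty tuple is sparse. We need two further properties.

\begin{lemma}\label{lem:sparse}
\begin{enumerate}[(i)]
\item Let $O$ be the set of $r$-isolated times in one period of $\gamma_i$. Let $R\le r/2$, and let $\tilde m$ be the lift to $\HH$ of a finite measure $m$ on $X$. Then
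\[
\int_O\tilde m\big(B(\tilde\gamma_i(t),R)\big)\df t\le2R\,m(X).
\]
\item There is an absolute constant $C_*\ge1$ such that, for $r\ge1$, a $(C_*r,\eps/C_*)$-sparse tuple on $X$ is $(r,\eps)$-sparse on every surface $2$-bi-Lipschitz to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $x\in\HH$. The isolated points of lifts of $\gamma_i$ at distance less than $R$ from $x$ all lie on one lift, so they have total length at most $2R$. Integrate this over a fundamental domain against $\tilde m$.

(ii) By the Morse lemma, the image of a geodesic line under a $2$-bi-Lipschitz map is within an absolute distance $D$ of the corresponding line. A time that is not $r$-isolated on the new surface therefore gives an interval of length $2$ of times on $X$ that are not $(2r+4D+1)$-isolated. Times that are $(2D+5)$-separated give disjoint intervals. So the two measures of non-isolated times compare up to an absolute factor.
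\end{proof}

\subsection{Mirzakhani's integration formula}

By a \emph{subsurface} we mean a component $Y$ of the complement of finitely many disjoint simple closed geodesics. Its \emph{outer boundary} consists of the boundary curves that have $Y$ on one side only. The following estimates are standard.

\begin{lemma}\label{lem:mirz}
\begin{enumerate}[(i)]
\item If $n^2\le g$, the expected number of simple closed geodesics of length at most $t$ is at most $C\Lambda(t)$.
\item Let $n=0$, $k\in\{1,2\}$ and $J\subset[0,t]$. Consider ordered $k$-tuples of disjoint simple closed geodesics with lengths in $J$. The expected number with non-separating union is $\Lambda(J)^k(1+O((1+t^2)/g))$. The expected number with separating union is $O(\Lambda(t)^k/g)$.
\item Let $n=0$ and fix $m\ge1$. The expected number of subsurfaces with $|\chi|=m$, boundary length at most $t'$ and outer boundary length at most $t$ is at most $C_m(1+t')^{C_m}e^{t/2}g^{-m}$.
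\end{enumerate}
\end{lemma}

\begin{proof}
Apply the integration formula of \cite{Mi07}. The volume ratio $V_{g,n}(x)/V_{g,n}$ is at most $\prod_i\frac{\sinh(x_i/2)}{x_i/2}$, and for fixed $n$ it equals this product up to a factor $1+O(|x|^2/g)$. Ratios and sums of products of volumes are estimated in \cite{Mi13}, \cite[Lemma 3.2]{MP} and \cite[Section 3]{GT}. This gives (i) and (ii), as in those papers. In (iii), the volume of $Y$ is a polynomial in its boundary lengths, and an outer curve of length $x$ contributes a factor at most $e^{x/2}$. The volumes of the possible complements of $Y$ sum to $O_m(g^{-m})V_{g,0}$.
\end{proof}

\subsection{Factorial moments}

For a tuple $\bg=(\gamma_1,\dots,\gamma_k)$ of distinct closed geodesics, write $\ell(\bg)\in\R^k$ for its vector of lengths. For $A\subset\R^k$, let $N^{(k)}(A)$ be the number of such tuples with $\ell(\bg)\in A$. We put $N=N^{(1)}$ and let $\Lambda^k$ be the product measure. For disjoint sets $J_i$, the joint factorial moments of the counts $N(J_i)$ are the expectations of $N^{(k)}(J_1^{k_1}\times\dots\times J_l^{k_l})$. If the $\Lambda(J_i)$ are fixed and these moments converge to $\prod_i\Lambda(J_i)^{k_i}$, then the counts converge to independent Poisson variables \cite[Chapter 1]{Bo}.

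\section{Lower bounds for gradients of length functions}\label{sec:grad}

In this section we prove Theorem \ref{thm:gradient}. Fix finitely many distinct closed geodesics $\gamma$, of total length $T$, and real coefficients $c_\gamma$. Put
\[
\Theta=\sum_\gamma c_\gamma\Theta_\gamma,\qquad M=\sup_X|\Theta|,
\]
where $|\Theta|$ is the pointwise hyperbolic norm. By Gardiner's formula and Lemma \ref{lem:wp}(i),
\begin{equation}\label{eq:M}
M\le Cs^{-1}\Big\|\sum_\gamma c_\gamma\nabla\ell_\gamma\Big\|.
\end{equation}
Our aim is to bound the coefficients in terms of $M$.

\subsection{A potential for weighted geodesics}

Let $\lambda\subset\HH$ be a line and let $d$ be the distance to it. Define
\[
u_\lambda=\sinh d\,\arctan(1/\sinh d)-1 .
\]
Then $-u_\lambda$ is comparable to $e^{-2d}$, and its first two derivatives are $O(e^{-2d})$. As a function of $d>0$ it satisfies
\[
u_\lambda''-u_\lambda=-\sech^2d,\qquad u_\lambda'\tanh d-u_\lambda=\sech^2d,\qquad u_\lambda'(0^+)=\pi/2 .
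\]
In Fermi coordinates, the first two identities say that $\Hess u_\lambda-u_\lambda\,\mathsf g=\operatorname{Re}\Theta_\lambda$ off $\lambda$, where $\mathsf g$ is the hyperbolic metric.

Let $u=\sum_\lambda c_\lambda u_\lambda$, where $\lambda$ runs over all lifts of our curves and $c_\lambda$ is the coefficient of the curve under $\lambda$. Only $O(e^d)$ lifts pass within distance $d$ of a given point, so the series and its derivatives converge locally uniformly. The function $u$ is continuous and $\Gamma$-invariant, and
\begin{equation}\label{eq:hess}
\Hess u-u\,\mathsf g=\operatorname{Re}\Theta\qquad\text{off the curves.}
\end{equation}

Each component $\Omega$ of the complement of the curves in $X$ lifts to convex subsets of $\HH$. If $\pi_1(\Omega)$ is non-elementary, then $\overline\Omega$ contains its \emph{core}, the quotient of the convex hull of the limit set. Let $U$ be the set of points that lie in a core at distance more than $1$ from its boundary.

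\begin{lemma}\label{lem:core}
We have $\Area(X\setminus U)\le5T$. Moreover, $|u|\le M$ on every core, and $|u|+|\nabla u|\le2M$ on $U$.
\end{lemma}

\begin{proof}
The components $\Omega$ have total perimeter $2T$. The complement of the cores consists of discs, once-punctured discs and annuli. By the hyperbolic isoperimetric inequality, the area of each is at most the length of the part of its boundary that runs along $\partial\Omega$. The cores have total boundary length at most $2T$, so their points within distance $1$ of the boundary have area at most $2T\sinh1$. Since $2+2\sinh1<5$, the first claim follows.

Let $x$ lie in the interior of the convex hull. Call a unit vector $e$ at $x$ \emph{free} if it points to a hyperbolic fixed point of the stabilizer of the lifted component. Such points are dense in the limit set. The ray in a free direction avoids all the curves and projects to a bounded subset of $X$, so $u$ and $u'$ are bounded along it. By \eqref{eq:hess}, $|u''-u|\le M$ along the ray. Integrating $(e^{-t}(u+u'))'=e^{-t}(u''-u)$ gives
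\[
|u(x)+\mathrm{d}u_x(e)|\le M .
\]
Every open half-circle of directions contains a free one. So we can choose $e$ with $u(x)\,\mathrm{d}u_x(e)\ge0$, which gives $|u(x)|\le M$. This extends to the closed core by continuity.

If $x$ lies over $U$, every half-plane at distance $1$ from $x$ has limit points in the interior of its ideal boundary. Hence for each unit vector $e_0$ there is a free $e$ with $\langle e,e_0\rangle\ge\tanh1$. Take $e_0$ parallel to $\nabla u$, with the sign of $u(x)$. This gives $|u|+\tanh(1)|\nabla u|\le M$, and $\tanh1>\frac12$.
\end{proof}

This already settles the case of one curve.

\begin{lemma}\label{lem:single}
If $5\ell_\gamma<\Area(X)$, then $\|\nabla\ell_\gamma\|\ge cs^3\ell_\gamma^{-2}$.
\end{lemma}

\begin{proof}
Take the single curve $\gamma$ with coefficient $1$. By Lemma \ref{lem:core} there is a core. Let $\beta$ be one of its boundary geodesics. It is homotopic to a boundary curve of $\Omega$ of length at most $2\ell_\gamma$. Let $d$ be the distance between these two curves in the annulus they bound. Projection onto $\beta$ contracts by a factor $\cosh d$, so $s\cosh d\le2\ell_\gamma$. All terms of $u$ have the same sign. At a suitable point of $\beta$ we therefore have
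\[
M\ge|u|\ge ce^{-2d}\ge cs^2\ell_\gamma^{-2}.
\]
Now apply \eqref{eq:M}.
\end{proof}

For several curves we use the hyperboloid model $\HH\subset\R^{2,1}$. For $p\in\HH$, let $|v|_p^2=\langle v,v\rangle+2\langle v,p\rangle^2$. This is a Euclidean norm, and
\begin{equation}\label{eq:norms}
|\langle v,q\rangle|\le|v|_q\le e^{d(p,q)}|v|_p\qquad(p,q\in\HH).
\end{equation}
A line $\lambda$ has a unit spacelike normal $e_\lambda$, defined up to sign, with $|\langle e_\lambda,q\rangle|=\sinh d(q,\lambda)$.

\begin{lemma}\label{lem:jump}
Let $x,y\in B(p,r_0)$ lie over $U$. Orient the normals of the lifts crossed by the segment $[x,y]$ in the direction of crossing. Then
\[
\Big|\sum_{\lambda\text{ crossed}}c_\lambda e_\lambda\Big|_p\le C(r_0)M .
\]
\end{lemma}

\begin{proof}
Consider $F(z)=\nabla u(z)-u(z)z\in\R^{2,1}$. Off the curves, $\mathrm{d}F(v)=\nabla_v\nabla u-uv$. By \eqref{eq:hess}, this gives $|\mathrm{d}F(v)|_z\le M|v|$. Across a lift $\lambda$, the function $F$ jumps by $\pi c_\lambda e_\lambda$. Finally, $|F(x)|_x$ and $|F(y)|_y$ are at most $2M$ by Lemma \ref{lem:core}. Integrate along the segment and use \eqref{eq:norms}.
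\end{proof}

\subsection{Proof of Theorem \ref{thm:gradient}}

Apply the construction above to $\gamma_0,\dots,\gamma_k$ with coefficients $c_0,\dots,c_k$. For part (i), omit $\gamma_0$. In both cases $T\le(k+1)(L+3)$. Isolation always refers to the tuple $(\gamma_1,\dots,\gamma_k)$. Fix $i\ge1$ and a lift $\tilde\gamma_i$.

Let $r_0\ge1$ and $r\ge2r_0$. Call an $r$-isolated time $t$ \emph{open} if both of the halves into which $\tilde\gamma_i$ cuts $B(\tilde\gamma_i(t),r_0)$ contain points over $U$. Each half has area $\pi(\cosh r_0-1)$. Apply Lemma \ref{lem:sparse}(i) to the area measure on $X\setminus U$. It shows that the isolated times that are not open have measure at most
\[
\frac{10r_0T}{\pi(\cosh r_0-1)}.
\]
Choose $r_0$ so that this is at most $\eps L$. Then in each period the times that are not open have measure at most $2\eps L$.

Let $m(t)$ be the number of lifts of $\gamma_0$ that meet $B(\tilde\gamma_i(t),r_0)$. Suppose that $m(t)=0$ at some open time. A segment joining points over $U$ in the two halves then crosses $\tilde\gamma_i$ and no other lift. Lemma \ref{lem:jump} gives $|c_i|\le CM$. When $\gamma_0$ is omitted this always applies, and \eqref{eq:M} proves part (i).

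Suppose now that $m(t)\ge1$ at every open time. Put $R=r/2$, and choose $r$ so large that $R/(R-r_0)\le1+\eps$. A line meeting $B(\tilde\gamma_i(t),r_0)$ has length at least $2(R-r_0)$ inside $B(\tilde\gamma_i(t),R)$. Lemma \ref{lem:sparse}(i), applied to the length measure of $\gamma_0$, gives
\[
\int_{\text{open times in one period}}m(t)\df t\le(1+\eps)(L+3).
\]
The open times have measure at least $L-3-2\eps L$. So, for large $L$, those with $m(t)\ge2$ have measure at most $4\eps L$. Call $t$ \emph{good} if it is open and $m(t)=1$. The times that are not good have measure at most $6\eps L$ in each period. Hence every interval of length $7\eps L$ contains a good time.

Take a good time $t_0$, and let $\lambda$ be the lift of $\gamma_0$ that it sees. Lifts of distinct closed geodesics have no common endpoint. So there is a first time $b>t_0$ at which $q=\tilde\gamma_i(b)$ is at distance $r_0$ from $\lambda$. Choose a good time $t\in[t_0,b)$ with $b-t\le7\eps L$, and put $p=\tilde\gamma_i(t)$. The line $\lambda$ meets $B(p,r_0)$, so it is the only lift of $\gamma_0$ that does.

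Join points over $U$ in the two halves of $B(p,r_0)$ by a segment. If the segment misses $\lambda$, then $|c_i|\le CM$ as before. Otherwise Lemma \ref{lem:jump} gives
\[
|c_ie_{\tilde\gamma_i}+c_0e_\lambda|_p\le CM .
\]
Pair this vector with $q$, which is orthogonal to $e_{\tilde\gamma_i}$. By \eqref{eq:norms},
\[
|c_0|\sinh r_0\le Ce^{7\eps L}M.
\]
Since $|e_{\tilde\gamma_i}|_p=1$ and $|e_\lambda|_p\le C$, it follows that $|c_i|\le Ce^{7\eps L}M$.

Write $v=\sum_{j=0}^kc_j\nabla\ell_{\gamma_j}$. By \eqref{eq:M}, we have shown in all cases that $|c_i|\le Cs^{-1}e^{7\eps L}\|v\|$ for $i\ge1$. Lemma \ref{lem:wp}(ii) then gives
\[
|c_0|\,\|\nabla\ell_{\gamma_0}\|\le Cs^{-3}Le^{7\eps L}\|v\|.
\]
Together with Lemma \ref{lem:single}, this proves part (ii). \qed

\section{Counting closed geodesics in wide windows}\label{sec:count}

We now collect the counting estimates that the moment computation needs. Let $n\le g$ and $1\ll L\ll g$. Let $\nu=\nu_g$ be a probability measure on $\M_{g,n}$ whose density has an $e^{o(L)}$-Lipschitz logarithm.

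\begin{definition}\label{def:adm}
The sequence $(\nu,L)$ is \emph{admissible} if there are sets $\E$ with $\nu(\E)\to1$, radii $\rho=e^{-o(L)}$ and a constant $c_0\in(0,1)$ such that the $\rho$-neighbourhood $\E^+$ of $\E$ has the following properties for large $g$.
\begin{enumerate}[\rm(A1)]
\item On $\E^+$ we have $\sys(X)\ge e^{-o(L)}$ and $N([0,L+3])\le e^{L+o(L)}$.
\item On $\E^+$, outside a set of measure at most $e^{-c_0L}$, we have $|N(J)-\Lambda(J)|\le e^{(1-c_0)L}$ for all intervals $J\subset[L-3,L+3]$.
\item For all $k,r,\eps$ there is $c>0$ with the following property. The number of $k$-tuples with lengths in $[L-3,L+3]$ that are not $(r,\eps)$-sparse has $\nu$-integral over $\E^+$ at most $e^{(k-c)L}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:adm}
The sequence $(\nu,L)$ is admissible in each of the following cases.
\begin{enumerate}[(i)]
\item The hypotheses of Theorem \ref{thm:general} hold.
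\item $\nu=\PP_{g,n}$ with $n\ll\sqrt g$ and $\log g\ll L\ll g$.
\item $\nu=\PP_{g,0}$ with $1\ll L\le A\log g$, for a constant $A\ge1$.
\end{enumerate}
\end{proposition}

\subsection{Lengths much larger than $\log g$}\label{sec:long}

In this subsection $X$ is $\kappa$-regular and $\log g\ll L\ll g$. In particular, powers of $g$ and of $1/s$ are $e^{o(L)}$. The first lemma is a uniform prime geodesic theorem. For closed surfaces, compare \cite{WX}.

\begin{lemma}\label{lem:pgt}
For every interval $J\subset[L-3,L+3]$, we have $|N(J)-\Lambda(J)|\le e^{(1-\kappa/5)L+o(L)}$.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty((L-4,L+4))$, and let $h$ be the even function with $h(t)=2\phi(t)\sinh(t/2)/t$ for $t>0$. The point-pair invariant with Selberg transform $\hat h$ is
\[
K(d)=-\frac1{\sqrt2\,\pi}\int_d^\infty\frac{h'(t)\df t}{\sqrt{\cosh t-\cosh d}};
\]
see \cite{Iw}. It vanishes for $d>L+4$ and satisfies $|K|\le C\|\phi\|_{C^1}$. Let $X'$ be $X$ with its cusps cut off along horocycles of length $e^{-2L}$. We integrate $\sum_{\gamma\in\Gamma}K(d(z,\gamma z))$ over $X'$ in two ways.

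Hyperbolic elements contribute nothing outside $X'$. Their total is therefore $2\sum_\gamma\sum_{j\ge1}\phi(j\ell_\gamma)/j$, where $\gamma$ runs over closed geodesics. By \eqref{eq:crude}, the terms with $j\ge2$ are at most $e^{L/2+o(L)}\|\phi\|_{C^0}$. The identity contributes $O(g\|\phi\|_{C^1})$. In a cusp of width one, the translation by $j$ contributes only at heights between $c|j|e^{-L/2}$ and $e^{2L}$. So the parabolic elements give $O(nLe^{L/2}\|\phi\|_{C^1})$.

On the spectral side, the constant function gives
\[
\hat h(i/2)\big(1+O(e^{-2L})\big)=2\int\phi\df\Lambda+O(\|\phi\|_{C^0}).
\]
For $\lambda\ge\kappa$, integration by parts shows that
\[
\big|\hat h\big(\sqrt{\lambda-1/4}\big)\big|\le Ce^{(1-\kappa)L}\|\phi\|_{C^4}(2+\lambda)^{-2}.
\]
The kernel of $(2+\Delta)^{-2}$ on $\HH$ is $O((1+d)e^{-2d})$. On $X$, its value at $(z,z)$ is therefore at most $C\max(1,1/\inj(z))$, and the integral of this over $X'$ is $O(g/s+nL)$. Altogether,
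\[
\Big|\sum_\gamma\phi(\ell_\gamma)-\int\phi\df\Lambda\Big|\le e^{(1-\kappa)L+o(L)}\|\phi\|_{C^4}.
\]
Now approximate the indicator of $J$ from above and below at scale $e^{-\kappa L/5}$.
\end{proof}

\begin{lemma}\label{lem:ld}
Fix $k,r,\eps$. For large $g$, at most $e^{(k-\kappa\eps/40)L}$ of the $k$-tuples with lengths in $[L-3,L+3]$ fail to be $(r,\eps)$-sparse.
\end{lemma}

\begin{proof}
Put
\[
T=\sqrt{\log(g/L)},\qquad m=\lfloor(L-3)/T\rfloor,\qquad\theta=e^{-\kappa T/2}.
\]
Then $T\to\infty$, and $\ell/m\in[T,T+1]$ for all $\ell\in[L-3,L+3]$. Call a point \emph{thin} if its injectivity radius is less than $\kappa\log g$, and \emph{thick} otherwise.

Let $P$ and $P^+$ be the operators that average over balls of radius $T+3$ and $T+5$ in $\HH$. By the spectral gap, their norms on functions of mean zero are at most $C(1+T)e^{-\kappa T}\le\theta$.

Run $k$ independent stationary walks $x^i_0,\dots,x^i_m$ with transition operator $P$, one after another, and join consecutive points by geodesic segments. A step is a \emph{return} if it ends within distance $r+2$ of the paths traced before that step. Let $\mathcal B$ be the event that at least $\eps m/3$ steps are returns or end at thin points.

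\emph{Reduction to $\mathcal B$.} Take a tuple that is not sparse. Start each curve at a point outside the standard cusp neighbourhoods, and order all times first by curve and then along the curve. Every non-isolated time has a partner time on another lift, at distance less than $r$. After possibly reversing the order of the curves and their orientations, some $\gamma_i$ has a set of times of measure at least $\eps L/2$ whose partner does not come later.

By averaging, there is $a\in[-\ell_{\gamma_i}/m,0]$ such that this set contains at least $\eps m/3$ of the sample times $t_j=a+j\ell_{\gamma_i}/m$, $1\le j\le m$. On the other curves we sample with $a=0$.

Say that the walks \emph{follow} the tuple if, for suitable lifts, each point $x_j$ is within distance $1$ of the corresponding sample point. In that case the segments of the walks stay within distance $1$ of the geodesics. Let $t_j$ be one of the sample times found above. If its partner lies in $(t_{j-1},t_j]$ on the same curve, there is a non-trivial loop of length at most $T+r+3$ at $x_j$, so $x_j$ is thin. Otherwise the step to $x_j$ is a return. Thus $\mathcal B$ occurs.

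The injectivity radius at the initial sample points is at least $cse^{-T}=e^{-o(L)}$. Hence the walks follow a given tuple with probability at least
\[
e^{-o(L)}(ce^{-T})^{km}=e^{-kL-o(L)}.
\]
Conversely, each curve that is followed corresponds to a deck transformation taking $x_0$ to within distance $2$ of $x_m$. So a given realization follows at most $e^{o(L)}$ of our tuples. The number of tuples is therefore at most $e^{kL+o(L)}\PP(\mathcal B)$.

\emph{Estimate of $\PP(\mathcal B)$.} Call a return \emph{unlikely} if, given the past, the probability of a return at that step was less than $\theta^{1/2}$. The probability of at least $\eps m/9$ unlikely returns is at most $2^{km}\theta^{\eps m/18}$.

Let $D$ be the $(r+2)$-neighbourhood of the complete paths, so that $\Area(D)\le CL$. Every other return starts in the set $B=\{P1_D\ge\theta^{1/2}\}$. On the $2$-neighbourhood of $B$ we have $P^+1_D\ge c\theta^{1/2}$. The mean of $P^+1_D$ is $O(e^{-T^2})$, which is much smaller. By Chebyshev's inequality, this neighbourhood has area at most $C\theta L$.

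Fix in advance a maximal $1$-separated set of thick points. It has at most $Cg$ elements. The thick part of $B$ is covered by unit balls about at most $p=\lceil C\theta L\rceil$ of them. The number of ways to choose these centres is at most
\[
(Cg/p)^p\le\exp\big(C\theta T^2L+C\log g\big)=e^{o(L)}.
\]
For each choice, let $Q$ be the union of the balls and the thin set. Its area is at most $g^{1-\kappa}+Cp\le\theta^2\Area(X)$, so $\|1_QP\|\le2\theta$. Hence $h$ prescribed points of the walks all lie in $Q$ with probability at most $(2\theta)^{h-k}$.

If $\mathcal B$ occurs with fewer than $\eps m/9$ unlikely returns, then at least $\eps m/9$ points of the walks lie in one of these sets $Q$. Since $m=o(L)$ and $mT\sim L$, we obtain
\[
\PP(\mathcal B)\le2^{km}\theta^{\eps m/18}+e^{o(L)}2^{k(m+1)}(2\theta)^{\eps m/9-k}\le e^{-\kappa\eps L/36+o(L)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}(i) and (ii)]
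For (i), let $\E$ be the set of $\kappa$-regular surfaces and let $\rho=g^{-2/\kappa}$. By Lemma \ref{lem:wp}(iii), every surface in $\E^+$ is $2$-bi-Lipschitz to one in $\E$. It is therefore $(\kappa/100)$-regular for large $g$. Properties (A1), (A2) and (A3) follow from \eqref{eq:crude}, Lemma \ref{lem:pgt} and Lemma \ref{lem:ld} respectively.

For (ii), we check that the random surface is $\kappa$-regular with high probability, for some $\kappa>0$. A uniform spectral gap holds with high probability by \cite{Mi13} when $n=0$. When $n\ll\sqrt g$, the gap even tends to $\frac14$ in probability \cite{Hu,HHMTWZ}. The systole bound follows from Lemma \ref{lem:mirz}(i).

A point with $\inj<R$ lies on a simple loop of length less than $2R$. This loop is homotopic to a cusp or to a simple closed geodesic, and each homotopy class accounts for area $O(e^R)$. By Lemma \ref{lem:mirz}(i), the expected area of such points is $O(e^R(e^{2R}+n))$. For $R=\frac1{10}\log g$ this is $O(g^{3/5})$, and Markov's inequality concludes.
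\end{proof}

\subsection{Lengths of order at most $\log g$}\label{sec:short}

Here $n=0$ and $1\ll L\le A\log g$. We use two published counting results.

First, a closed surface has at most $Cge^t$ closed geodesics of length at most $t$ \cite[Theorem 4.1.6 and Lemma 6.6.4]{Bu}.

Second, let $Y$ be a compact connected hyperbolic surface with geodesic boundary and $|\chi(Y)|=m$, and let $0<\eps_1<\frac12$. Wu and Xue \cite{WX} proved that the number of $k$-tuples of closed geodesics of total length at most $t$ that fill $Y$ is at most
\begin{equation}\label{eq:wx}
C(k,\eps_1,m)(1+t)^{k-1}\exp\big(t-\tfrac{1-\eps_1}2\,\ell(\partial Y)\big).
\end{equation}

\begin{lemma}\label{lem:short}
Fix $r$ and $k\in\{1,2\}$, and consider $k$-tuples with lengths at most $L+4$. The expected number of tuples of each of the following kinds is $O(e^{kL}g^{-1/2})$.
\begin{enumerate}[(i)]
\item Tuples whose union is connected and is not a simple curve.
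\item Tuples of disjoint simple curves whose union has a shortest orthogeodesic of length less than $r$, which joins the two curves if $k=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=k(L+4)$ and $m_0=\lceil2A\rceil+4$.

(i) The tuple fills a subsurface $Y$ with $\ell(\partial Y)\le2t$. For $|\chi(Y)|<m_0$, combine \eqref{eq:wx} for $\eps_1=1/(10A)$ with Lemma \ref{lem:mirz}(iii), summing over unit intervals of boundary length. The resulting bound is $L^Ce^{(1+\eps_1)t}/g$, which suffices.

If $|\chi(Y)|\ge m_0$, build the union of the curves as a connected graph, one edge at a time. At each step the Euler characteristic of the filled subsurface drops by at most one. So $X$ contains a subsurface with $|\chi|=m_0$ and boundary length at most $2t$. By Lemma \ref{lem:mirz}(iii), this has probability at most $L^Ce^tg^{-m_0}\le g^{-3}$. On that event we bound the number of tuples by $(Cge^L)^k$.

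(ii) A shortest orthogeodesic is simple and its interior misses the curves. Together with the curves it spans a pair of pants, whose boundary includes the curves and has length at most $4t+2r$. Its outer boundary has length at most $2t+2r$. This remains true when the arc joins the two sides of a single curve, since that curve is then not outer. Each pair of pants accounts for at most six tuples, so Lemma \ref{lem:mirz}(iii) gives the bound $L^Ce^{t+r}/g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}(iii)]
Let
\[
\E=\{X:\ \sys(X)\ge1/L,\ N([0,L+4])\le Le^L\},\qquad\rho=L^{-4}.
\]
By Lemmas \ref{lem:mirz}(i) and \ref{lem:short}(i), $\PP_{g,0}(\E)\to1$. Lemma \ref{lem:wp}(iii) gives (A1). Put $c=1/(2A)$, so that $g^{-1/2}\le e^{-cL}$.

A tuple that is not sparse contains a single curve or a pair of one of the kinds in Lemma \ref{lem:short}. Bounding the number of choices for its other curves by (A1) proves (A3).

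For (A2), let $N_*(J)$ count the simple non-separating geodesics with length in $J\subset[L-3,L+3]$. By Lemmas \ref{lem:mirz}(ii) and \ref{lem:short}(i), its mean is $\Lambda(J)(1+O(L^2/g))$ and its variance is $O(e^{(2-c)L})$. By the same lemmas, the remaining geodesics number $O(e^{(1-c)L})$ in expectation.

Apply Chebyshev's inequality to $N_*([L-3,t])$, with deviation $e^{(1-c/4)L}$, at the points $t$ of a grid of mesh $e^{-cL/4}$. Apply Markov's inequality, with the same deviation, to the remaining geodesics. The total probability of failure is $O(e^{-cL/4})$. By monotonicity between grid points, (A2) holds with $c_0=c/5$.
\end{proof}

\section{Poisson statistics}

Throughout this section $(\nu,L)$ is admissible. Define the cutoff
\[
\zeta(X)=\max\big(0,\,1-2d_{\rm WP}(X,\E)/\rho\big),\qquad Z=\int\zeta\df\nu,
\]
so that $Z\to1$.

\subsection{Translating the lengths}

Consider the space of pairs $(X,\bg)$, where $\bg$ is a $k$-tuple of distinct closed geodesics on $X$. It is the quotient by the mapping class group of a countable union of copies of Teichm\"uller space. It carries the measure $\hat\nu$ given by summing over $\bg$ and integrating against $\nu$. For fixed $\eta>0$, put
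\[
\tau=e^{-\eta L},\qquad\delta=e^{-5\eta L},\qquad\xi=e^{-\eta L/2}.
\]

\begin{lemma}\label{lem:flow}
For large $g$ and each $t\in[-\delta,\delta]^k$, there is an injective map $(X,\bg)\mapsto(X',\bg)$, defined on the pairs with $\zeta(X)>0$, $\sigma(\bg)\ge\tau$ and all lengths at most $L+2$, with the following properties.
\begin{enumerate}[(i)]
\item It adds $t$ to $\ell(\bg)$.
\item Its Jacobian with respect to $\hat\nu$ is $1+O(\xi)$.
\item $X'$ lies in $\E^+$, is $2$-bi-Lipschitz to $X$, and satisfies $|\zeta(X')-\zeta(X)|\le\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell_i=\ell_{\gamma_i}$. Let $G=(\langle\nabla\ell_i,\nabla\ell_j\rangle)$ be the Gram matrix, whose least eigenvalue is $\sigma^2$. The map is the time-one flow of
\[
V=\sum_{i,j}t_j(G^{-1})_{ij}\nabla\ell_i .
\]
This vector field is equivariant under the mapping class group, and $\mathrm{d}\ell_i(V)=t_i$.

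By (A1) and Lemma \ref{lem:wp}(ii), the gradients, Hessians and Laplacians of the $\ell_i$ are $e^{o(L)}$ over $\E^+$. In particular, $\sigma$ is $e^{o(L)}$-Lipschitz there. As long as $\sigma\ge\tau/2$, we have
\[
\|V\|\le C\delta/\tau,\qquad|\operatorname{div}V|\le\delta\tau^{-4}e^{o(L)}=e^{-\eta L+o(L)}.
\]
Here the second bound uses $\nabla(G^{-1})=-G^{-1}(\nabla G)G^{-1}$. A trajectory thus moves a distance $O(e^{-4\eta L})$. This is too little for it to leave $\E^+$ or to reach $\sigma=\tau/2$, so the flow exists up to time one. The remaining claims follow from Lemma \ref{lem:wp}(iii) and the Lipschitz bounds for $\zeta$ and for the logarithm of the density.
\end{proof}

Given $r$ and $\eps$, let $S_k(A)$ be the number of $(r,\eps)$-sparse $k$-tuples with $\ell(\bg)\in A$. Let $E_k(A)$ be the number of $k$-tuples with $\ell(\bg)\in A$ whose first $k-1$ entries form an $(r,\eps)$-sparse tuple. Then $S_k\le E_k$.

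\begin{lemma}\label{lem:sandwich}
Fix $k_0\ge1$. There are $r,\eps,c>0$ such that, for large $g$, all $1\le k\le k_0+1$ and all Borel sets $A\subset[L-1,L+1]^k$,
\[
(Z-e^{-cL})\Lambda^k(A)\le\int\zeta S_k(A)\df\nu\le\int\zeta E_k(A)\df\nu\le(Z+e^{-cL})\Lambda^k(A).
\]
\end{lemma}

\begin{proof}
Put $\eps=c_0/(80(k_0+1))$, and take $r\ge1$ large enough for Theorem \ref{thm:gradient} with all $k\le k_0+1$. The area condition of that theorem holds because $L\ll g$.

We first average over translates. Suppose that $10k\eta\le c_0$, and let $0\le w\le1$ be a function supported in $\E^+$. For $a\in[L-1,L+1]^k$, (A2) gives
\[
N^{(k)}(a+[0,\delta]^k)=\delta^k\prod_i\Lambda'(a_i)\,(1+O(\xi))
\]
outside the exceptional set. By (A1), the exceptional set contributes at most $e^{(k-c_0)L+o(L)}$ to an integral of this count. That is $O(\xi)$ times the main term. By Fubini's theorem,
\begin{equation}\label{eq:avg}
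\begin{aligned}
\delta^{-k}\int_{[0,\delta]^k}\int wN^{(k)}(A+t)\df\nu\df t
&=\delta^{-k}\int_A\int wN^{(k)}(a+[0,\delta]^k)\df\nu\df a\\
&=\Big(\int w\df\nu+O(\xi)\Big)\Lambda^k(A).
\end{aligned}
\end{equation}

\emph{Upper bound.} Take $\eta=8\eps$. By Theorem \ref{thm:gradient}(ii), every tuple counted by $E_k(A)$ over $\E^+$ has $\sigma\ge\tau$. Put $w=\min(1,\zeta+\xi)1_{\E^+}$. For every $t\in[0,\delta]^k$, Lemma \ref{lem:flow} gives
\[
\int\zeta E_k(A)\df\nu\le(1+O(\xi))\int wN^{(k)}(A+t)\df\nu .
\]
Average over $t$ and apply \eqref{eq:avg}.

\emph{Lower bound.} Let $S_k^*$ count the $(C_*r,\eps/C_*)$-sparse tuples. Take a new $\eta>0$ so small that $10k\eta$ is less than both $c_0$ and the constant in (A3) for these parameters. Then \eqref{eq:avg} also holds with $S_k^*$ in place of $N^{(k)}$.

By Theorem \ref{thm:gradient}(i), the tuples counted by $S_k^*$ have $\sigma\ge\tau$. Apply Lemma \ref{lem:flow} with translation $-t$. By Lemma \ref{lem:sparse}(ii), the images of these tuples are $(r,\eps)$-sparse. With $w=\max(0,\zeta-\xi)$, we obtain
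\[
\int\zeta S_k(A)\df\nu\ge(1-O(\xi))\int wS_k^*(A+t)\df\nu .
\]
Averaging over $t$ completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:poisson}, \ref{thm:clt} and \ref{thm:general}}

The two bounds of Lemma \ref{lem:sandwich} match up to an exponentially small error. This lets us remove the restriction to sparse tuples.

\begin{proposition}\label{prop:moments}
Let $W=W_g\subset[L-1,L+1]$ be Borel sets with $\Lambda(W)\le e^{o(L)}$, and fix $k_0\ge1$. There are $c'>0$ and probability measures $\nu'$, at total variation distance $o(1)$ from $\nu$, such that
\[
\int N^{(k)}(A)\df\nu'=\Lambda^k(A)+O(e^{-c'L})
\]
for all $k\le k_0$ and all Borel sets $A\subset W^k$.
\end{proposition}

\begin{proof}
Take $r,\eps,c$ from Lemma \ref{lem:sandwich}. Let $\mathcal F$ be the event that some tuple of size at most $k_0$ with lengths in $W$ is not sparse. The shortest non-sparse initial segment of such a tuple is counted by $E_j(W^j)-S_j(W^j)$ for some $j\le k_0$. Hence
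\[
\int_{\mathcal F}\zeta\df\nu\le\sum_{j=1}^{k_0}2e^{-cL}\Lambda(W)^j\le e^{-cL+o(L)} .
\]
Put $H=e^{cL/(2k_0)}$, and let $\mathcal G$ be the event that $N(W)\le H$ and $\mathcal F$ does not occur. With the convention $S_0=1$, we have
\[
E_{k+1}(W^{k+1})=S_k(W^k)\,(N(W)-k).
\]
So for $0\le k\le k_0$, treating the cases $N(W)\le H$ and $N(W)>H$ separately,
\[
\int_{\mathcal G^c}\zeta S_k(W^k)\df\nu\le H^{k_0}\int_{\mathcal F}\zeta\df\nu+\frac1{H-k}\int\zeta E_{k+1}(W^{k+1})\df\nu\le e^{-cL/(2k_0)+o(L)} .
\]
On $\mathcal G$ we have $N^{(k)}(A)=S_k(A)$. Let $\nu'$ be the normalization of $\zeta1_{\mathcal G}\,\nu$. The case $k=0$ shows that the normalizing constant is $Z$ up to an exponentially small error, and $Z\to1$. The other cases, together with Lemma \ref{lem:sandwich}, give the stated moments.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:poisson}, \ref{thm:clt} and \ref{thm:general}]
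Convergence in distribution can be checked along subsequences. We may therefore assume that $L/\log g$ is bounded or tends to infinity. Then $(\nu,L)$ is admissible by Proposition \ref{prop:adm}.

For the Poisson law, let $W$ be the union of the windows. Apply Proposition \ref{prop:moments} and let $k_0$ tend to infinity sufficiently slowly with $g$. This yields measures $\nu'$ under which all joint factorial moments of the counts converge to those of independent Poisson variables. So the counts have the required limit under $\nu'$. They have the same limit under $\nu$, since the total variation distance tends to zero.

For the Gaussian law, let $W$ be the single window, so that $\Lambda(W)=b$. A central moment about $b$ of order $k\le k_0$ is a linear combination of factorial moments, with coefficients $O(b^k)$. Under $\nu'$ it thus differs from that of a Poisson variable of mean $b$ by $O(b^ke^{-c'L})=o(1)$. Again let $k_0\to\infty$ slowly. All moments of $(N(W)-b)/\sqrt b$ converge to the Gaussian moments under $\nu'$, and the conclusion transfers to $\nu$.
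\end{proof}

\section{Gaps and perturbations}

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
As before, we may assume admissibility. For $x>0$, let $V(x)$ be the proportion of points $y\in I$ for which $(y,y+x]$ contains no $y_j$.

Proposition \ref{prop:moments} applies to arbitrary sequences of windows. So, uniformly over $y,y'\in I$ with $|y-y'|>x$, one such interval is empty with probability $e^{-x}+o(1)$, and both are empty with probability $e^{-2x}+o(1)$. The mean of $V(x)$ therefore tends to $e^{-x}$, and its variance tends to $0$.

By (A2), with high probability $I$ contains $(1+o(1))|I|$ of the $y_j$, and all gaps meeting $I$ have length $o(|I|)$. Hence
\[
\frac1{|I|}\sum_{y_j\in I}\max(0,\,y_{j+1}-y_j-x)=V(x)+o(1)\longrightarrow e^{-x}
\]
in probability. The left side is convex in $x$, so its right derivative converges to $-e^{-x}$ for each $x>0$. This derivative is
\[
-\frac{\#\{j:\ y_j\in I,\ y_{j+1}-y_j>x\}}{|I|},
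\]
which proves the claim for $x>0$. The case $x=0$ follows by letting $x$ decrease to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perturb}]
Let $\mathcal D$ be the ball of radius $g^{-A}$ about $X_g$ in Teichm\"uller space. For large $A$, Lemma \ref{lem:wp}(iii) shows that the systole is bounded away from zero on it. The Weil-Petersson metric is negatively curved, so the volume of $\mathcal D$ is at least the Euclidean one, which is $\exp(-O(g\log g))$.

A mapping class that identifies two points of $\mathcal D$ is represented by a $2$-bi-Lipschitz self-map of $X_g$. With $s=g^{-1/\kappa}$, the homotopy class of such a map is determined by its values on an $(s/100)$-net, known up to an error $s/100$. There are thus at most $\exp(g^{C})$ such classes, where $C\ge2$ depends only on $\kappa$. So the image of $\mathcal D$ in moduli space has volume at least $\exp(-2g^C)$ for large $g$.

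The whole moduli space has volume $\exp(O(g\log g))$ \cite{Mi13}. For large $A$, it follows that the points at distance more than $g^{-A/2}$ from $X_g$ have $\nu_g$-measure at most $\exp(3g^C-g^{A/2})$, which tends to $0$. The remaining surfaces are $(\kappa/100)$-regular by Lemma \ref{lem:wp}(iii). The logarithm of the density is $g^A$-Lipschitz, and $g^A=e^{o(L)}$. Theorem \ref{thm:general} and Corollary \ref{cor:gaps} now apply.
\end{proof}

\end{document}
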